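\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathabx}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Pc}{\mathcal P}\newcommand{\Jc}{\mathcal J}\newcommand{\Tc}{\mathcal T}
\newcommand{\II}{\mathcal I}\newcommand{\cinfty}{\mathcal C^\infty}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}\newcommand{\bX}{\mathbf X}
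\newcommand{\mult}{\operatorname{mult}}
\newcommand{\x}{{\tt x}}\newcommand{\mr}{\mathrm}

\begin{document}

\title{The Nash-Tognoli theorem with bounded degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\contentsname}{Table of Contents}
{\footnotesize\setcounter{tocdepth}{2}\tableofcontents}

\section{Introduction}

\subsection{The idea of bounded-degree models and overview of the contents}
This paper studies how simple, birationally and arithmetically, a nonsingular algebraic model of a compact smooth manifold can be. We prove that every compact $n$-dimensional manifold is the real locus of a smooth projective variety over $\Q$ that covers $\PP^n$ with a number of sheets bounded in terms of $n$ alone.

By the Nash-Tognoli theorem \cite{nash,to1}, every compact smooth manifold $M$ is diffeomorphic to a nonsingular real algebraic set, called an algebraic model of $M$. Ghiloni and Savi \cite{GS} showed that the model can be chosen $\Q$-nonsingular and $\Q$-algebraic, in the sense of the subfield-algebraic geometry of Fernando and Ghiloni \cite{FG}. Both proofs use polynomial approximations of uncontrolled degree, so they give no control on the function field of the model or on its points with algebraic coordinates.

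Nash conjectured that a connected $M$ has a rational model. For nonsingular models this fails in every dimension $n\geq2$ (see Subsection \ref{related}). The distance of an $n$-dimensional variety from being rational is measured by its \emph{degree of irrationality}, the least degree of a dominant rational map to $\PP^n$ (see \cite{bdelu}).

\begin{itemize}
\item[] \textit{Question A.} How badly does Nash's conjecture fail? Must the degree of irrationality of a nonsingular model grow with the topological complexity of $M$?
\item[] \textit{Answer A.} No. For each $n$ there is an integer $d_n$ such that \emph{every compact smooth $n$-manifold is diffeomorphic to the real locus of a smooth projective geometrically irreducible variety over $\Q$ having a generically finite $\Q$-morphism onto $\PP^n$ of degree $\leq d_n$} (Theorem \ref{main}).
\end{itemize}

Question D of \cite[Subsect.1.1]{FG} asks whether the ideal $\II_\Q(X)$ of a $\Q$-algebraic set $X$ can be recovered from its rational points, and in general it cannot. Let us allow a change of model and points of small degree.

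\begin{itemize}
\item[] \textit{Question B.} Does $M$ have a model that is determined by its algebraic points of degree bounded independently of $M$?
\item[] \textit{Answer B.} Yes. \emph{Every non-empty compact smooth $n$-manifold has an irreducible model $X\subset\R^{2n+1}$, defined over $\Q$, in which the points of degree $\leq d_n$ over $\Q$ are dense for the Euclidean topology} (Corollary \ref{corQ}).
\end{itemize}

A $\Q$-irreducible real algebraic set may split over $\R$ into Galois conjugate pieces, see \cite[Subsect.3.1]{FG}.

\begin{itemize}
\item[] \textit{Question C.} Which manifolds can be Galois conjugate to one another?
\item[] \textit{Answer C.} Cobordism is the only constraint. \emph{If $K$ is a number field with $r\geq1$ real embeddings, compact $n$-manifolds $M_1,\ldots,M_r$ are the $r$ real loci of one smooth projective $n$-dimensional $K$-variety if and only if they are cobordant.} The bound $d_n$ still applies, whatever the field $K$ (Theorem \ref{main} and Corollary \ref{corGal}).
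\end{itemize}

Here is the idea of the proof. We cut out $M$ in a fixed product $B\times G$, where $B$ is the $n$-sphere, by equations that are polynomials of \emph{bounded} degree along $G$ with \emph{arbitrary smooth} coefficients along $B$. Approximating the coefficients raises the degree along $B$ only, so B\'ezout's theorem bounds the number of sheets over $B$. To find the equations, we reach $M$ from a standard manifold by $n-1$ rounds of surgery. A round may involve arbitrarily many handles. However, their cores have dimension less than $n$, so after a perturbation they meet each fiber of $B\times G\to B$ with bounded multiplicity. A whole round can then be performed by interpolation in bounded degree.

\vspace{2mm}
\textsc{Section \ref{s2}} introduces $G$ and the systems of equations just described, which we call presentations. It shows how presentations of $M_1,\ldots,M_r$ produce one variety over $K$.

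\textsc{Section \ref{s3}} contains the interpolation results.

\textsc{Section \ref{s4}} is the core of the paper. It proves that all compact $n$-manifolds have presentations of one fixed degree.

\textsc{Section \ref{s5}} deduces the results above and records what remains open. In particular, we obtain neither density of the rational points themselves nor a useful numerical value of $d_n$.

Appendix \ref{app} proves two lemmas of differential topology that follow classical arguments.

\subsection{Earlier work on the subject}\label{related}
$(\mr{i})$ Nonsingular rational models do not exist in general. This is due to Comessatti \cite{com} for $n=2$, to Koll\'ar \cite{ko1} for $n=3$, and to Viterbo for hyperbolic manifolds of dimension $n\geq3$ (see \cite{kh}). The known positive results relax the problem in other directions. For $n=3$, Benedetti and Marin \cite{bm} allow singular models and Koll\'ar \cite{ko2} allows nonprojective ones. Mikhalkin \cite{mk} proves a topological version with smooth blow-ups and blow-downs. See \cite{man} for a survey.

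$(\mr{ii})$ Over $\Q$, the closest results are \cite[Thm.1.7]{GS}, which Corollary \ref{corQ} strengthens, and its relative version \cite{savi}. Models defined over $\Q$ were considered in \cite{to2,bt}, by arguments reported to be incomplete in \cite[Subsect.1.2]{FG}. Banecki \cite{ban} has shown that a submanifold of $\R^N$ of codimension $\geq2$ can be approximated by biregular copies of any of its algebraic models. Hence, over $\R$, our bound holds for such approximations too. The study of the topology of conjugate varieties goes back to Serre \cite{serre}.

$(\mr{iii})$ Maps from $n$-manifolds to $\R^n$ with boundedly many points in each fiber appear in the work of Gromov \cite{gr}. We do not use his results, and we have to bound the complex fibers as well. Three classical ideas enter our proof: Seifert's approximation of complete intersections \cite{sei}, Tognoli's device of adding and then removing an algebraic representative of the cobordism class \cite{to1}, and Tougeron's argument that map germs are finite in general \cite{toug}.

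\subsection{Conventions}
The integer $n\geq1$ is fixed. Manifolds are smooth, have no boundary unless otherwise stated, and may be empty or disconnected. Cobordism is unoriented unless otherwise stated. Varieties over a field are written in boldface. If $\bX$ is a variety over $K$ and $\sigma:K\to\R$ is an embedding, then $\bX_\sigma(\R)$ is the real locus of the variety obtained by applying $\sigma$ to the equations of $\bX$.

For $X\subset\R^N$ and $F\in\{\Q,\R\}$, let $\II_F(X)\subset F[\x]$ be the ideal of polynomials vanishing on $X$. Following \cite{FG}, $X$ is \emph{$\Q$-algebraic} if it is the zero set of $\II_\Q(X)$. Such a set is \emph{$\Q$-irreducible} if $\II_\Q(X)$ is prime, and \emph{defined over $\Q$} if $\II_\R(X)=\II_\Q(X)\R[\x]$. It is \emph{$\Q$-nonsingular} if $\operatorname{Spec}(\Q[\x]/\II_\Q(X))$ is smooth of dimension $\dim(X)$ at each point of $X$.

\section{Presentations of manifolds}\label{s2}

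\emph{In Sections \ref{s2}--\ref{s4} we fix a cobordism class $c$ of compact $n$-manifolds. There are finitely many such classes \cite{thom}, so constants depending on $c$ are bounded in terms of $n$.}

\subsection{The ambient variety}
By \cite{mi1}, the class $c$ contains the real locus $P$ of a disjoint union (possibly empty) of products of projective spaces and Milnor hypersurfaces. This union is smooth and projective over $\Q$. The embedding $[z]\mapsto zz^T/z^Tz$ of a projective space in a space of matrices makes $P$ a $\Q$-nonsingular $\Q$-algebraic subset of the equator $S^{m-1}\cap\{y_m=0\}$ of the unit sphere of some $\R^m$. We take $m\geq2n+4$.

Let $\bG\subset\Af^e_\Q$ be the variety of quadruples $x=(\Pi,S,u,y)$, where $\Pi,S$ are symmetric $(m\times m)$-matrices and $u,y$ are $m$-vectors, such that
$$
\Pi^2=\Pi,\quad \operatorname{tr}\Pi=n+1,\quad S\Pi=\Pi S,\quad \Pi u=u,\quad \operatorname{tr}(S^2)+u^Tu+y^Ty=1.
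$$
The matrices $\Pi$ parametrize the open subset of a Grassmannian formed by the subspaces on which the standard quadratic form is nondegenerate, and $\bG$ is a bundle of smooth affine quadrics over this subset. Thus, $\bG$ is smooth and geometrically irreducible, of some dimension $g\geq m$. Let $\bB\subset\Af^{n+1}_\Q$ be the unit sphere, with coordinates $b$, and set $\bA:=\bB\times\bG$. The real loci $B$, $G$ and $A=B\times G$ are compact and connected. Denote $\pi:A\to B$ the projection.

\begin{lem}\label{tangent}
The tangent bundle $TA$ is stably isomorphic to the bundle $E$ with fiber $\operatorname{im}\Pi$. Its stable classifying map $\tau:A\to BO$ induces isomorphisms on the homotopy groups of degree $\leq n-1$.
\end{lem}
\begin{proof}
Let $\mr{Gr}$ be the real Grassmannian of the matrices $\Pi$. Its normal bundle $\nu$ in the space of symmetric matrices has fiber $\{S:S\Pi=\Pi S\}$. As $G$ is the sphere bundle of $\nu\oplus E\oplus\R^m$, the bundle $TG\oplus\R$ is the pullback of $T\mr{Gr}\oplus\nu\oplus E\oplus\R^m$. This gives the first assertion. Hence $\tau$ is the composition $A\to\mr{Gr}\to BO$. The first map is a bundle with $(n-1)$-connected fibers, and the second is $(n+1)$-connected.
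\end{proof}

Fix a rational point $b_0\in B$. For $y\in P$, let $\Pi(y)$ be the orthogonal projection onto $T_yP\oplus\R e_m$, where $e_m$ is the last standard basis vector. It is a $\Q$-regular function of $y$, being given by linear algebra from the gradients of local equations over $\Q$. We identify $P$ with its image in $A$ under
\begin{equation}\label{embP}
y\mapsto\big(b_0,(\Pi(y),0,0,y)\big),
\end{equation}
which is again $\Q$-nonsingular and $\Q$-algebraic. Let $p_1,\ldots,p_s\in\Q[b,x]$ generate $\II_\Q(P)$ and set $p:=\sum_ip_i^2$. The zero set of $p$ in $A$ is $P$. The differentials $dp_i$ span the conormal bundle of $P$, so the $p_i$ generate the ideal of smooth functions on $A$ vanishing on $P$. Fix $\delta\geq2$ bounding the degrees in $x$ of the $p_i$ and of a system of generators of the ideal of $\bG$.

\subsection{Presentations and their degree}
For $D\in\N$, define the following spaces of functions on $A$:
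$$\textstyle
\Pc_D:=\big\{\sum_{|\alpha|\leq D}\varphi_\alpha(b)x^\alpha:\varphi_\alpha\in\cinfty(B)\big\},\qquad \Jc_D:=p_1\Pc_D+\cdots+p_s\Pc_D.
$$
Observe that $\Jc_D\subset\Pc_{D+\delta}$, $\Jc_D\Pc_{D'}\subset\Jc_{D+D'}$ and $p\in\Jc_\delta$.

\begin{defn}
Given smooth maps $w:A\to\R^{g-1}$ and $\rho:A\to\R$, set $W(w,\rho):=\{w=0,\rho\geq0\}$. The pair $(w,\rho)$ is \emph{admissible} if $dw$ is surjective at each point of $W(w,\rho)$ and $d(w,\rho)$ is surjective at each point of $\{w=0,\rho=0\}$. In this case, $W(w,\rho)$ is a compact $(n+1)$-manifold with boundary $\{w=0,\rho=0\}$.

If moreover $w$ and $\rho$ vanish on $P$, then $P$ is a union of components of this boundary, and we set $N(w,\rho):=\partial W(w,\rho)\setminus P$. A \emph{presentation of degree $\leq D$} of a manifold $M$ is an admissible pair with all its components in $\Jc_D$ such that $N(w,\rho)$ is diffeomorphic to $M$. $\sqbullet$
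\end{defn}

\begin{remark}\label{stable}
As $A$ is compact, admissibility is a $\mathcal C^1$-open condition. By Ehresmann's theorem, the boundaries in a smooth one-parameter family of admissible pairs are isotopic. In particular, a pair in $\Jc_D^g$ that is $\mathcal C^1$-close to a presentation of $M$ is again a presentation of $M$. $\sqbullet$
\end{remark}

\subsection{From presentations to varieties over number fields}
Set $\bU:=\bA\setminus\{p=0\}$ and $\ell(D):=(D+\delta)^e$.

\begin{prop}\label{alg}
Let $K$ be a number field with real embeddings $\sigma_1,\ldots,\sigma_r$, where $r\geq1$. Let $D\geq\delta+n$, and suppose that $M_1,\ldots,M_r$ have presentations of degree $\leq D$. Then there exists $F\in K[b,x]^g$ such that:
\begin{itemize}
\item[$(\mr{i})$] $\sigma_iF$ is a presentation of $M_i$ of degree $\leq D$ for each $i$.
\item[$(\mr{ii})$] The affine scheme $\bX:=\{F=0\}\subset\bU_K$ is smooth and geometrically irreducible of dimension $n$, and $\bX_{\sigma_i}(\R)$ is diffeomorphic to $M_i$.
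\item[$(\mr{iii})$] Each geometric fiber of $\bX\to\bB_K$ is finite, of length $\leq\ell(D)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $V$ be the $\Q$-vector space spanned by the polynomials $p_ib^\beta x^\alpha$ with $|\alpha|\leq D$ and $|\beta|\leq h$. Take $h$ large. Then $V$ contains $pb^\beta x^\alpha$ for $|\beta|\leq1$ and $|\alpha|\leq n$. By Weierstrass' theorem on $B$ and Remark \ref{stable}, there are non-empty open sets $O_i\subset V_\R^g$ consisting of presentations of $M_i$. The image of $K$ under $(\sigma_1,\ldots,\sigma_r)$ is dense in $\R^r$. Thus, as $F$ ranges over the elements of $V_K^g$ with $\sigma_iF\in O_i$ for all $i$, the points $\sigma_1F$ are dense in $O_1$, hence Zariski dense in $V_\C^g$. These $F$ satisfy $(\mr{i})$, and $\bX_{\sigma_i}(\R)=N(\sigma_iF)$. The remaining properties are geometric, so it suffices to prove them for a general $F\in V_\C^g$.

The linear system $V$ embeds $\bU$ in a projective space, because it contains $p$ and the products of $p$ with all the coordinates. By Bertini's theorem \cite[Thm.6.3]{jou}, $g$ general members cut out a smooth irreducible variety of dimension $n\geq1$.

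Fix $b\in\bB(\C)$ and let $U_b$ be the fiber of $\bU(\C)$ over $b$. Suppose that $F=(F_1,\ldots,F_g)$ has infinitely many zeros in $U_b$, and let $k$ be the first index such that $\{F_1=\cdots=F_k=0\}\subset U_b$ has dimension $>g-k$. Then $F_k$ vanishes on one of the finitely many positive-dimensional irreducible components of $\{F_1=\cdots=F_{k-1}=0\}$. Polynomials of degree $\leq n$ separate any $n+1$ points, so this imposes at least $n+1$ independent linear conditions on $F_k$. Hence the constructible set of pairs $(b,F)$ with infinite zero set has dimension at most $n+\dim V_\C^g-(n+1)$. It follows that, for general $F$, all the fibers are finite.

Each fiber is then a finite open subscheme of a subscheme of $\C^e$ defined by polynomials of degree $\leq D+\delta$. Its points are still isolated zeros of $e$ general linear combinations of these polynomials. By B\'ezout's theorem \cite[\S12.3]{fu}, its length is at most $(D+\delta)^e$.
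\end{proof}

\section{Interpolation in bounded degree}\label{s3}

\subsection{Multiplicity and integral sets}

\begin{defn}
Let $f:Z\to B$ be a smooth map. For $z\in Z$, let $\mu_z(f)$ be the dimension of the quotient of the ring of smooth germs at $z$ by the ideal generated by the pullbacks of the germs vanishing at $f(z)$. The \emph{multiplicity of $f$ on} $C\subset Z$ is
$$\textstyle
\mult(f,C):=\sup_{b\in B}\sum_{z\in C\cap f^{-1}(b)}\mu_z(f).\ \sqbullet
$$
\end{defn}

By Nakayama's lemma, $\mu_z(f)$ can be computed with formal power series. It does not increase under restriction to a submanifold. In Proposition \ref{alg}, we therefore have $\mult(\pi|_N,N)\leq\ell(D)$ for $N=N(\sigma_iF)$.

\begin{lem}\label{generic}
There exists $\mu_n\in\N^*$ with the following property. If $Z$ is a manifold of dimension $<n$ and $Z_0\subset Z$ is closed, every smooth map $Z\to B$ is a $\cinfty$-limit of maps $f$ that agree with it on $Z_0$ and satisfy $\mult(f,Z\setminus Z_0)\leq\mu_n$.
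\end{lem}

The proof is given in Appendix \ref{app}.

\begin{defn}
Let $k\in\N^*$. A compact set $C\subset A$ is \emph{$k$-integral} if there are monic polynomials $H_1,\ldots,H_e$ of degree $k$ in one variable, with coefficients in $\cinfty(B)$, such that $H_i(b,x_i)=0$ for all $(b,x)\in C$ and all $i$. $\sqbullet$
\end{defn}

If $C$ is $k$-integral and $a\in A$, then $C\cup\{a\}$ is $(k+1)$-integral.

\begin{lem}\label{integral}
We have:
\begin{itemize}
\item[$(\mr{i})$] Let $f_\theta:Z\to A$ be smooth maps depending smoothly on a real parameter $\theta$ near $0$, and let $C\subset Z$ be compact. If $\mult(\pi\circ f_0,C)\leq k$, then $C$ has a compact neighborhood $C'$ such that $f_\theta(C')$ is $k$-integral for all small $\theta$.
\item[$(\mr{ii})$] If a submanifold $Z$ of $A$ lies in a $k$-integral set, then $\mult(\pi|_Z,Z)\leq k^e$.
\end{itemize}
\end{lem}
\begin{proof}
$(\mr{i})$ Fix $b\in B$, let $z\in C$ lie over $b$ and set $\mu:=\mu_z(\pi\circ f_0)$. The germ at $(z,0)$ of the map $(z',\theta)\mapsto(\pi(f_\theta(z')),\theta)$ has a local algebra of dimension $\mu$. By Malgrange's preparation theorem \cite[Ch.IV]{gg}, the ring of smooth germs at $(z,0)$ is generated by $\mu$ elements as a module over the ring of smooth germs at $(b,0)$. By the Cayley-Hamilton theorem, $x_i\circ f_\theta$ satisfies a monic equation of degree $\mu$ over the latter ring.

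Multiply these equations over the finitely many $z\in C$ lying over $b$, and by a power of the variable to reach degree $k$. As $C$ is compact, the resulting equation holds whenever $z'$ is near $C$, $\pi(f_\theta(z'))$ is near $b$ and $\theta$ is small. Cover $B$ by finitely many such neighborhoods and combine the equations by a partition of unity on $B$. The result is still monic of degree $k$.

$(\mr{ii})$ The local algebra of $\pi|_Z$ at $(b,x)$ is a quotient of the ring of smooth germs at $x\in\R^e$ modulo $H_1(b,x_1),\ldots,H_e(b,x_e)$, with $b$ fixed. The dimension of this ring is the product of the multiplicities of the roots $x_i$. These products add up to at most $k^e$.
\end{proof}

\subsection{Interpolation of jets and equations of discs}

\begin{lem}\label{interp}
If $C\subset A$ is $k$-integral and $\varphi\in\cinfty(A)$, there exists $\varphi'\in\Pc_{2ke}$ such that $\varphi-\varphi'$ and its differential vanish at each point of $C$.
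\end{lem}
\begin{proof}
Extend $\varphi$ and the coefficients of the $H_i$ smoothly to the ambient affine spaces. Mather's division theorem \cite{mather} states that a smooth function of $(t,z)\in\R\times\R^N$ is a smooth multiple of a given monic polynomial in $t$ with coefficients smooth in $z$, plus a polynomial in $t$ of smaller degree with coefficients smooth in $z$. Divide $\varphi$ by $H_1(b,x_1)^2$ with respect to $x_1$, then divide the coefficients of the remainder by $H_2(b,x_2)^2$ with respect to $x_2$, and so on. The final remainder $\varphi'$ lies in $\Pc_{2ke}$, and $\varphi-\varphi'$ lies in the ideal generated by the $H_i^2$.
\end{proof}

\begin{cor}\label{equation}
Let $\Delta^+\subset A$ be a submanifold with trivial normal bundle that lies in a $k$-integral set, and let $\Delta\subset\Delta^+$ be compact. Then there exists $q\in\Pc_{4(k+1)e}$, a finite sum of squares of smooth functions, whose zero set is $\Delta$ and such that $\operatorname{dist}(\cdot,\Delta^+)^2=O(q)$ near $\Delta$.
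\end{cor}
\begin{proof}
Choose a smooth function $\varphi_0$ on $A$ with zero set $\Delta$, and smooth functions $\varphi_1,\ldots,\varphi_a$ that are normal coordinates of $\Delta^+$ near $\Delta$. Let $f_0,\ldots,f_a$ be the functions provided by Lemma \ref{interp}. Near $\Delta$, the set $\{f_1=\cdots=f_a=0\}$ is a submanifold that contains $\Delta^+$ and has the same dimension. So the two coincide in an open neighborhood $O$ of $\Delta$, where $f_1,\ldots,f_a$ are again normal coordinates. The common zero set of $f_0,\ldots,f_a$ in $O$ is $\Delta$.

For $z\in A\setminus O$, add $z$ to the integral set and apply Lemma \ref{interp} to $\varphi_0$. This gives an element of $\Pc_{2(k+1)e}$ that vanishes on $\Delta$ but not at $z$. Finitely many of these have no common zero in the compact set $A\setminus O$. Let $q$ be the sum of their squares and those of $f_0,\ldots,f_a$.
\end{proof}

\section{Presentations of uniformly bounded degree}\label{s4}

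\subsection{The starting manifolds}

\begin{defn}
Let $N$ be a compact $n$-manifold, let $\Sigma$ be a finite (possibly empty) disjoint union of copies of $S^{j-1}$ and let $\varphi:\Sigma\times\R^{n+1-j}\to N$ be an embedding. The \emph{round of surgery of index $j$} along $\varphi$ replaces each copy of $S^{j-1}\times D^{n+1-j}$ with $D^j\times S^{n-j}$. $\sqbullet$
\end{defn}

The resulting manifold depends only on the isotopy class of the framed submanifold $\Sigma\subset N$.

\begin{lem}\label{cobordism}
There is a finite set $\Tc$ of compact connected $n$-manifolds such that every compact $n$-manifold is obtained from a finite disjoint union of copies of members of $\Tc$ by $n-1$ rounds of surgery, of indices $1,\ldots,n-1$.
\end{lem}

The proof is given in Appendix \ref{app}. The essential point is that the indices $n$ and $n+1$ do not occur.

\begin{prop}\label{seeds}
There exists $D_0\geq\delta+n$ such that every finite disjoint union $F$ of copies of members of $\Tc$ that belongs to the class $c$ has a presentation of degree $\leq D_0$.
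\end{prop}
\begin{proof}
Let $H\subset B$ be the open hemisphere centered at $b_0$. Let $V$ be a compact $(n+1)$-manifold with boundary, and choose an embedding $y:V\to S^{m-1}$. Embed $V$ in $A$ by $z\mapsto(b_0,(\Pi_z,0,0,y(z)))$, where $\Pi_z$ is the orthogonal projection onto $dy(T_zV)$. By Lemma \ref{tangent}, the normal bundle is stably trivial. Its rank is $g-1>n+1$, so it is trivial. Enlarge $V$ by an open collar to $V^+$, and take a compact neighborhood $O\subset\pi^{-1}(H)$ of $V$ inside a trivialized tubular neighborhood of $V^+$. Let $w$ be equal to the normal coordinates on $O$. Let $\rho$ be negative outside $O$ and on $V^+\setminus V$, positive in the interior of $V$, and with $d\rho|_{V^+}\neq0$ along $\partial V$. Then $(w,\rho)$ is admissible, $W(w,\rho)=V$ and
\begin{equation}\label{neg}
\rho<0\ \text{ outside }\pi^{-1}(H).
\end{equation}
We use this construction in two finite families of cases.

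First, for $T\in\Tc$, take $V:=T\times[0,1]$ and approximate. We obtain an admissible pair of polynomials $(w_T,\rho_T)$ that satisfies \eqref{neg} and has boundary $T\sqcup T$.

Second, let $F_0$ be a disjoint union of \emph{distinct} members of $\Tc$ that belongs to $c$. Take $V$ with $\partial V=F_0\sqcup P$, and choose $y$ of the form $(z,t)\mapsto z\cos t+e_m\sin t$ on a collar of $P$. The embedding of $V$ then extends \eqref{embP}. The components of $(w,\rho)$ vanish on $P$, so they have the form $\sum_ip_if_i$ with $f_i$ smooth. Approximating the $f_i$ by polynomials, we obtain a presentation $(w_{F_0},\rho_{F_0})$ of $F_0$ that satisfies \eqref{neg}.

Now write $F=F_0\sqcup\bigsqcup_{i=1}^h(T_i\sqcup T_i)$, with $F_0$ as above and $T_i\in\Tc$. Choose open spherical caps $H_0=H,H_1,\ldots,H_h$ with disjoint closures, diffeomorphisms $\psi_i$ of $B$ with $\psi_i(H_i)=H$, and a partition of unity $\chi_0,\ldots,\chi_h$ on $B$ with $\chi_i=1$ on $H_i$. Define
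$$\textstyle
(w,\rho):=\chi_0\cdot(w_{F_0},\rho_{F_0})+p\sum_{i=1}^h\chi_i\cdot(w_{T_i},\rho_{T_i})\circ(\psi_i\times\mr{id}_G).
$$
Over each cap, this is a positive multiple of the corresponding pair. Elsewhere, $\rho<0$. Thus, $(w,\rho)$ is a presentation of $F$. The functions $\chi_i$ and the maps $\psi_i$ involve only $b$, so its degree is bounded in terms of the finitely many pairs chosen above.
\end{proof}

\subsection{Surgery in bounded degree}
For $D\geq\delta+n$, define
$$
k(D):=\ell(D)^e+\mu_n,\qquad \Phi(D):=2D+\delta+4(k(D)+1)e.
$$

\begin{thm}[Surgery in bounded degree]\label{surgery}
Suppose that $N$ has a presentation of degree $\leq D$, where $D\geq\delta+n$. If $N'$ is obtained from $N$ by a round of surgery of index $j\in\{1,\ldots,n-1\}$, then $N'$ has a presentation of degree $\leq\Phi(D)$.
\end{thm}
\begin{proof}
Write $\ell:=\ell(D)$ and $k:=k(D)$. By Proposition \ref{alg} with $K=\Q$, we may assume that $N=N(w,\rho)$, with $(w,\rho)\in\Jc_D^g$ and $\mult(\pi|_N,N)\leq\ell$. Set $W:=W(w,\rho)$, and let $Y\supset W$ be the $(n+1)$-manifold of the zeros of $w$ at which $dw$ is surjective. Let $\varphi:\Sigma\times\R^{n+1-j}\to N$ define the surgery, and identify $\Sigma$ with $\varphi(\Sigma\times\{0\})$. We proceed in four steps.

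\textsc{Step I.} \emph{A collar of bounded multiplicity.} Identify a neighborhood of $N$ in $Y\setminus P$ with the product of $N$ and an interval with coordinate $t=-\rho$. For small $\theta$, define the embedding
$$
\gamma_\theta:\Sigma\times(-3,3)\to Y,\qquad \gamma_\theta(\zeta,s):=\big(\varphi(\zeta,(s,0,\ldots,0)),\theta s\big).
$$
The image of $\gamma_0$ lies in $N$, so $\pi\circ\gamma_0$ has multiplicity $\leq\ell$. By Lemma \ref{integral}$(\mr{i})$, we can fix $\theta>0$ such that $\gamma:=\gamma_\theta$ maps $\Sigma\times[-2,2]$ onto an $\ell$-integral set. By Lemma \ref{integral}$(\mr{ii})$,
\begin{equation}\label{collar}
\mult(\pi\circ\gamma,\Sigma\times(-2,2))\leq\ell^e.
\end{equation}
As $\rho\circ\gamma=-\theta s$, the map $\gamma$ is transverse to $N$ in $Y$ along $\Sigma$. Thus, $\varphi$ frames the normal bundle of $\gamma$ in $Y$ along $\Sigma$, and this framing extends in the variable $s$. We obtain a trivialization $(\kappa,dw)$ of the normal bundle of $\gamma$ in $A$, with values in $\R^{n+1-j}\times\R^{g-1}$, where $\kappa$ restricts to the given framing in $Y$.

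\textsc{Step II.} \emph{The cores.} Let $\Delta^+$ be obtained from $\Sigma\times(-2,1]$ by attaching a $j$-disc to each sphere of $\Sigma\times\{1\}$, and set $\Delta:=\Delta^+\setminus(\Sigma\times(-2,-1))$. We claim: \emph{$\gamma|_{\Sigma\times(-2,1]}$ extends to an embedding of $\Delta^+$ in $A$ such that the trivialization of the normal bundle extends, the attached discs do not meet $W$, and $\mult(\pi|_{\Delta^+},\Delta^+)\leq k$.}

On the boundary of an attached disc, the normal trivialization and the standard tangent framing of the disc trivialize $\gamma^*TA$. This gives a null-homotopy of $\tau\circ\gamma$ on that sphere. As $j\leq n-1$, Lemma \ref{tangent} lifts it to $A$. So $\gamma$ extends over the disc in such a way that the trivialization of $\gamma^*TA$ extends stably. Since $j+(n+1)<n+g$, general position makes the extension an embedding whose attached discs avoid $W$. The normal trivialization extends stably. Hence it extends, because $\pi_{j-1}(O(n+g-j))\to\pi_{j-1}(O)$ is injective. Finally, perturb the $B$-component in the interior of the discs by Lemma \ref{generic}, which applies because $j<n$. Together with \eqref{collar}, this proves the claim.

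We regard $\Delta^+$ as a subset of $A\setminus P$. By Lemma \ref{integral}$(\mr{i})$, $\Delta$ has a compact $k$-integral neighborhood $C$ in $\Delta^+$. Choose a smooth map $\widetilde w:A\to\R^{g-1}$ that vanishes on $C$ and whose differential along $C$ consists of the last $g-1$ components of the normal trivialization. Replace $\Delta^+$ with the interior of $C$. By Lemma \ref{interp}, applied to an extension of $(\widetilde w-w)/p$ from a neighborhood of $C$, there exists $\omega\in\Pc_{2ke}^{g-1}$ such that
\begin{equation}\label{jet}
\text{$w+p\omega$ and $\widetilde w$ have the same $1$-jet along $\Delta^+$.}
\end{equation}
In particular, $p\omega$ and its differential vanish on $\Delta^+\cap(\Sigma\times(-2,1])$. Let $q\in\Pc_{4(k+1)e}$ be the equation of $\Delta$ given by Corollary \ref{equation}.

\textsc{Step III.} \emph{Moving $\{w=0\}$ onto the cores.} Replace $\rho$ with $\rho-\lambda\|w\|^2\in\Jc_{2D+\delta}$, where $\lambda$ is a large constant. This changes neither $W$ nor admissibility. The compact set $\Omega:=\{\rho\geq0\}$ decreases to $W$ as $\lambda\to\infty$, so we may assume
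\begin{equation}\label{Omega}
\Omega\cap\Delta=\Sigma\times[-1,0].
\end{equation}
For $\varepsilon>0$ and $h\in[0,1]$, define
$$
w_h:=w+h\,\frac{\varepsilon^2}{\varepsilon^2+q}\,p\omega.
$$
Near $\Sigma\times[-1,0]$ we have $p\omega=O(q)$ and $d(p\omega)=O(\sqrt q)$, by Step II and Corollary \ref{equation}. Also, $dq=O(\sqrt q)$, because $q$ is a sum of squares. Hence, in a fixed neighborhood of this set, $w_h-w=O(\varepsilon^2)$ and
$$
d(w_h-w)=O\Big(\frac{\varepsilon^2q^{1/2}}{\varepsilon^2+q}+\frac{\varepsilon^2q^{3/2}}{(\varepsilon^2+q)^2}\Big)=O(\varepsilon).
$$
On the rest of $\Omega$, the function $q$ is bounded away from zero by \eqref{Omega}. Thus, the $1$-jet of $w_h$ tends to that of $w$ as $\varepsilon\to0$, uniformly on $\Omega$ and in $h$. Admissibility involves only the points of $\Omega$, so we can fix $\varepsilon$ such that all the pairs $(w_h,\rho)$ are admissible. They vanish on $P$.

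The manifolds $N_h:=N(w_h,\rho)$ are isotopic. They all contain $\Sigma$ and have the same tangent spaces along $\Sigma$, because the $1$-jet of $w_h$ there does not depend on $h$. Consequently, surgery on $N_1$ along $\Sigma$, with the framing $\kappa$, still gives $N'$.

Set $w':=(\varepsilon^2+q)w_1=(\varepsilon^2+q)w+\varepsilon^2p\omega$ and $W':=W(w',\rho)$. As $q$ and $dq$ vanish on $\Delta$, \eqref{jet} shows that $w'$ and $\varepsilon^2\widetilde w$ have the same $1$-jet along $\Delta$. So the manifold $Y'$ of the zeros of $w'$ at which $dw'$ is surjective contains $W'\cup\Delta$, and $\kappa$ frames the normal bundle of $\Delta$ in $Y'$.

\textsc{Step IV.} \emph{Attaching the handles.} For $\eta>0$, set $\rho':=q\rho+\eta p$. All the components of $(w',\rho')$ lie in $\Jc_{\Phi(D)}$. It remains to prove: \emph{for small $\eta$, the pair $(w',\rho')$ is admissible and $N(w',\rho')$ is diffeomorphic to $N'$.}

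As $\eta\to0$, the compact sets $W(w',\rho')$ decrease to $W'\cup\Delta$, so they eventually lie in $Y'$. From now on we work in $Y'$. On $(W'\cup\Delta)\setminus P$ we have $\rho'>0$. Near $P$, the function $\rho$ is a submersion with zero set $P$, so $p=\rho^2p'$ with $p'$ smooth, and $\rho'=\rho\,(q+\eta\rho p')$. Thus, in a fixed neighborhood of $P$, the zero set of $\rho'$ is $P$ and is regular. The other zeros of $\rho'$ form the level set $\{f=\eta\}$ of
$$
f:=tq/p,\qquad\text{where } t:=-\rho.
$$
For small $\eta$, they lie in any prescribed neighborhood of $N_1\cup\Delta_0$ in $\{t\geq0\}$. Here $\Delta_0:=\Delta\cap\{t\geq0\}$ is a union of $j$-discs with boundary $\Sigma$.

Choose tubular coordinates $(z,v)$ around a neighborhood of $\Delta_0$ in $\Delta$, with $v\in\R^{n+1-j}$ inducing $\kappa$, such that $t$ depends only on $z$ near $\Sigma$. Choose a vector field $\xi_0$ near $N_1$ with $\xi_0t=1$ that is tangent, in the tube, to the sets where $v$ is constant. In the tube, $q/p$ is a positive definite quadratic form in $v$, depending smoothly on $z$, plus $O(\|v\|^3)$. Hence $\xi_0\log(q/p)$ is bounded near $N_1$, and $v\partial_v\log f=2+O(\|v\|)$, where $v\partial_v$ is the radial field. So we can choose small $t_0,v_0>0$ such that, where $f>0$,
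$$
t\xi_0\log f\geq\tfrac12\ \text{ in the collar }\{t\leq2t_0\}\text{ of }N_1,\qquad
v\partial_v\log f\geq1\ \text{ if }\|v\|\leq2v_0.
$$
Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ near $[0,1]$ and supported in $(-2,2)$, and set
$$
\xi:=\beta(t/t_0)\,t\xi_0+\beta(\|v\|/v_0)\,v\partial_v.
$$
Let $L$ be the union of the collar $\{0\leq t\leq t_0\}$ of $N_1$ and the tube $\{z\in\Delta_0,\|v\|\leq v_0\}$, with the corner $\{t=t_0,\|v\|=v_0\}$ rounded. Its outer boundary $\partial L\setminus N_1$ is the result of the surgery on $N_1$ along $(\Sigma,\kappa)$, so it is diffeomorphic to $N'$.

The field $\xi$ is tangent to $N_1$ and to $\Delta_0$. It points strictly outward along the outer boundary, including the rounded corner, where it increases both $t$ and $\|v\|$. Moreover, $\xi f\geq f/2>0$ on $L\setminus(N_1\cup\Delta_0)$. Therefore, along each trajectory in this set, $f$ increases strictly from the limit $0$ until the trajectory reaches the outer boundary, which it does in finite time. If $\eta$ is smaller than the minimum of $f$ on the outer boundary, the level set $\{f=\eta\}$ is regular and the flow maps it diffeomorphically onto that boundary. As $\rho'=p(\eta-f)$, the pair $(w',\rho')$ is a presentation of $N'$, as required.
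\end{proof}

\begin{cor}\label{uniform}
There exists $D_c\geq\delta+n$ such that every compact $n$-manifold in the class $c$ has a presentation of degree $\leq D_c$.
\end{cor}
\begin{proof}
Surgery preserves the cobordism class. By Lemma \ref{cobordism}, Proposition \ref{seeds} and Theorem \ref{surgery}, we can take for $D_c$ the value at $D_0$ of the $(n-1)$-st iterate of $\Phi$.
\end{proof}

\section{The main theorem and its consequences}\label{s5}

\emph{Set $d_n:=2\max_c\ell(D_c)$, where $c$ ranges over the cobordism classes of compact $n$-manifolds. This integer depends only on $n$.}

\subsection{Models over number fields}

\begin{remark}\label{compactify}
Let $\bX$ be a smooth quasi-projective variety over a number field, with all its real loci compact. By resolution of singularities \cite{hir}, $\bX$ is a dense open subset of a smooth projective variety $\overline{\bX}$, which can be chosen so that a given morphism $\bX\to\PP^n$ extends to it. The set $\bX_\sigma(\R)$ is dense in $\overline{\bX}_\sigma(\R)$, because $\overline{\bX}$ is smooth, and it is closed. So the real loci do not change. $\sqbullet$
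\end{remark}

\begin{thm}[Nash-Tognoli theorem in bounded degree]\label{main}
Let $K$ be a number field with real embeddings $\sigma_1,\ldots,\sigma_r$, where $r\geq1$, and let $M_1,\ldots,M_r$ be compact $n$-manifolds. Say that a $K$-variety $\bX$ of pure dimension $n$ \emph{realizes} them if $\bX_{\sigma_i}(\R)$ is diffeomorphic to $M_i$ for each $i$. The following conditions are equivalent.
\begin{itemize}
\item[$(\mr{i})$] $M_1,\ldots,M_r$ are cobordant to one another.
\item[$(\mr{ii})$] They are realized by a smooth projective $K$-variety.
\item[$(\mr{iii})$] They are realized by a smooth projective geometrically irreducible $K$-variety having a generically finite morphism onto $\PP^n_K$ of degree $\leq d_n$.
\item[$(\mr{iii}')$] They are realized by a smooth affine geometrically irreducible $K$-variety having a morphism to $\Af^n_K$ whose geometric fibers are all finite, of length $\leq d_n$.
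\end{itemize}
In particular, if $K=\Q$, every compact $n$-manifold satisfies $(\mr{iii})$ and $(\mr{iii}')$.
\end{thm}
\begin{proof}
$(\mr{i})\Longrightarrow(\mr{iii}')$ Apply Corollary \ref{uniform} to the common class $c$, and then Proposition \ref{alg}. Compose $\bX\to\bB_K$ with a coordinate projection $\bB_K\to\Af^n_K$, which is finite and flat of degree $2$.

$(\mr{iii}')\Longrightarrow(\mr{iii})$ follows from Remark \ref{compactify}, and $(\mr{iii})\Longrightarrow(\mr{ii})$ is evident.

$(\mr{ii})\Longrightarrow(\mr{i})$ The Chern numbers of $\bX_{\sigma_i}(\C)$ are degrees of zero-cycles on $\bX$, so they do not depend on $i$. Neither do the Stiefel-Whitney numbers. Hence the manifolds $\bX_{\sigma_i}(\C)$ are cobordant. By \cite[Thm.24.4]{cf}, the complex locus of a smooth projective real variety is cobordant to the square of its real locus. Thus, the classes $[M_i]^2$ coincide. The cobordism ring is a polynomial ring over $\Z/2$ \cite{thom}, so the classes $[M_i]$ coincide.
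\end{proof}

\subsection{Models defined over $\Q$ and points of bounded degree}

\begin{cor}\label{corQ}
Let $M$ be a non-empty compact $n$-manifold. Every embedding $\psi:M\to\R^{2n+1}$ is a $\cinfty$-limit of embeddings whose image $X$ has the following properties:
\begin{itemize}
\item[$(\mr{i})$] $X$ is an irreducible $\Q$-nonsingular algebraic set defined over $\Q$.
\item[$(\mr{ii})$] The field of fractions of $\Q[\x]/\II_\Q(X)$ has degree $\leq d_n$ over a purely transcendental subfield $\Q(t_1,\ldots,t_n)$.
\item[$(\mr{iii})$] The points $a\in X$ with $[\Q(a):\Q]\leq d_n$ are dense in $X$ for the Euclidean topology. In particular, they determine $\II_\Q(X)$.
\end{itemize}
\end{cor}
\begin{proof}
Take $\bX\subset\Af^N_\Q$ and $f:\bX\to\Af^n_\Q$ as in Theorem \ref{main}$(\mr{iii}')$, and identify $M$ with $X':=\bX(\R)$. As $\bX$ is smooth and irreducible, every non-empty open subset of $X'$ is Zariski dense in $\bX$. Thus, $X'$ is $\Q$-nonsingular, and $f$ is a local diffeomorphism on a dense open subset of $X'$. It follows that $X'\cap f^{-1}(\Q^n)$ is dense in $X'$. Its points have degree $\leq d_n$, by the bound on the fibers.

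Approximate $\psi$ by a polynomial map over $\Q$, and use its components as $2n+1$ additional first coordinates on $\bX$. The generic projection theorem \cite[Cor.6.3.5]{FG} provides linear maps over $\Q$, arbitrarily close to the projection onto these coordinates, that send $X'$ $\Q$-biregularly onto a $\Q$-nonsingular $\Q$-algebraic set $X\subset\R^{2n+1}$. Such a map preserves the function field over $\Q$ and the degrees of points, which gives $(\mr{ii})$ and $(\mr{iii})$. The variety defined by $\II_\Q(X)$ is birational to $\bX$, so it is geometrically integral. Hence $\II_\Q(X)\R[\x]$ is a prime ideal of height $n+1$. It is contained in $\II_\R(X)$, which has the same height, so the two are equal. This proves $(\mr{i})$.
\end{proof}

\subsection{Real components of $\Q$-irreducible sets}

\begin{cor}\label{corGal}
Non-empty compact $n$-manifolds $M_1,\ldots,M_r$ are diffeomorphic to the $\R$-irreducible components of a $\Q$-irreducible $\Q$-nonsingular $\Q$-algebraic set if and only if they are cobordant to one another.
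\end{cor}
\begin{proof}
Suppose they are cobordant. Choose a totally real field $K$ of degree $r$, and take $\bX$ as in Theorem \ref{main}$(\mr{iii}')$. Regarded as an affine variety over $\Q$, it is smooth and irreducible. Over $\R$ it splits into the $r$ irreducible varieties $\bX_{\sigma_i}$, each with Zariski dense real locus. So its real locus is the required set.

Conversely, let $X$ be such a set, and let $\bX$ be the smooth locus of $\operatorname{Spec}(\Q[\x]/\II_\Q(X))$. Let $K$ be the algebraic closure of $\Q$ in its function field. As $\bX$ is normal, it is a geometrically irreducible $K$-variety. The $\R$-irreducible components of $X$ are the non-empty sets among the $\bX_\sigma(\R)$. Apply Remark \ref{compactify} and Theorem \ref{main}.
\end{proof}

\subsection{The size of the bound and rational points}

\begin{remarks}
$(\mr{i})$ The bound in Theorem \ref{main}$(\mr{iii}')$ must grow with $n$, as a standard use of Thom polynomials shows. Set $k:=\lfloor\sqrt{n/2}\rfloor$. Surgery below the middle dimension \cite[Ch.1]{wall} gives a compact $n$-manifold $M$ whose stable normal map $M\to BO$ is $\lfloor n/2\rfloor$-connected. The class $\det(\bar w_{k+j-i})_{i,j=1}^k$, formed from the normal Stiefel-Whitney classes, has degree $k^2\leq n/2$, so it is non-zero on $M$. By the Thom-Porteous formula \cite{por}, every smooth map $M\to\R^n$ has a point of corank $\geq k$. The local algebra at such a point has dimension $\geq2^k$.

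$(\mr{ii})$ This argument does not apply to $(\mr{iii})$, where fibers of positive dimension are allowed. We do not know whether the bound there can be taken independent of $n$.

$(\mr{iii})$ We do not know whether every compact manifold $M$ has a nonsingular model over $\Q$ with dense \emph{rational} points. This does hold for $M\times S^{g+3}$. As in the proof of Proposition \ref{seeds}, $M$ has a neighborhood $M\times\R^g$ in $A$, with normal coordinate $v$. Let $\rho\in\Q[b,x]$ approximate a function that equals $1-\|v\|^2$ for $\|v\|\leq2$ and is negative elsewhere. Then $\{(a,z)\in A\times\R^4:\|z\|^2=\rho(a)\}$ is a model of $M\times S^{g+3}$. Rational points are dense in $A$, since $G$ is a quadric bundle with a section over a Grassmannian. By Lagrange's four-square theorem, they are dense in the model. $\sqbullet$
\end{remarks}

\appendix
\section{Proofs of Lemmas \ref{generic} and \ref{cobordism}}\label{app}

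\subsection{Proof of Lemma \ref{generic}}
We follow Tougeron's argument \cite{toug}. Let $j:=\dim Z$. Consider a germ $f:(\R^j,0)\to(\R^n,0)$, let $I$ be the ideal generated by its components, and let $\mathfrak m$ be the maximal ideal. By Nakayama's lemma, $\mu_0(f)>k$ if and only if $I+\mathfrak m^{k+1}$ has codimension $>k$. This condition defines an algebraic set $\Theta_k$ of $k$-jets, invariant under changes of coordinates. For $k'>k$, the set $\Theta_{k'}$ lies over $\Theta_k$.

Let $\Theta$ be an irreducible component of $\Theta_k$, and let $f\in\Theta$ be a polynomial map of degree $\leq k$. Add $z_i^{k+1}$ to its $i$-th component for $i=1,\ldots,j$. The new map has the same $k$-jet and finitely many complex zeros, so its multiplicity at $0$ is finite. Hence, for large $k'$, the set $\Theta_{k'}$ does not contain the inverse image of $\Theta$, which is irreducible. It follows that the codimension of $\Theta_k$ tends to infinity. Fix $k$ for which it exceeds $j$, for every $j<n$.

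Apply the jet and multijet transversality theorems \cite[Ch.II]{gg} over $Z\setminus Z_0$, in the Baire space of the maps that agree with the given one on $Z_0$. A generic map $f$ satisfies $\mu_z(f)\leq k$ for each $z\notin Z_0$. Moreover, no $n+1$ distinct points of $Z\setminus Z_0$ have the same image, because $(n+1)j<n^2$. Set $\mu_n:=nk$. \qed

\subsection{Proof of Lemma \ref{cobordism}}
It suffices to treat a connected manifold $M$. For $n=1$, take $\Tc:=\{S^1\}$. For $n=2$, take the sphere, the torus and the projective plane, since connected sums are obtained by surgeries of index $1$.

Let $n\geq3$. The oriented and unoriented cobordism groups in dimension $n$ are finitely generated \cite{thom}. Let $\Tc$ consist of $S^n$ and connected representatives of generators of both groups. There is a connected cobordism from a connected sum $F'$ of members of $\Tc$ to $M$, which we choose orientable if $M$ is. Cancel its handles of indices $0$ and $n+1$, and order the others by index \cite[Thms.4.8\,\&\,8.1]{mi2}. Let $M'$ be the level reached after the handles of index $\leq n-1$.

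Seen from $M$, the remaining handles have index $1$. Hence $M'$ is the connected sum of $M$ and copies of $S^1\times S^{n-1}$. Indeed, the twisted $S^{n-1}$-bundle over $S^1$ does not occur if $M$ is orientable, and gives the same connected sum otherwise. So $M$ is obtained from $M'$ by surgeries on the circles $S^1\times\{*\}$, which have index $2\leq n-1$. Also, $F'$ is obtained from a disjoint union of copies of members of $\Tc$ by surgeries of index $1$. The trace of all these surgeries has only handles of indices $1,\ldots,n-1$. Ordering them by index gives the required rounds. \qed

\begin{thebibliography}{BDELU}

\bibitem[BT]{bt} E. Ballico, A. Tognoli: Algebraic models defined over $\mathbf Q$ of differential manifolds. {\em Geom. Dedicata} {\bf42} (1992), 155--161.

\bibitem[Ba]{ban} J. Banecki: Optimal embedding dimension in the Nash-Tognoli theorem. arXiv:2605.22928

\bibitem[BDELU]{bdelu} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery: Measures of irrationality for hypersurfaces of large degree. {\em Compos. Math.} {\bf153} (2017), 2368--2393.

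\bibitem[BM]{bm} R. Benedetti, A. Marin: D\'echirures de vari\'et\'es de dimension trois et la conjecture de Nash de rationalit\'e en dimension trois. {\em Comment. Math. Helv.} {\bf67} (1992), 514--545.

\bibitem[C]{com} A. Comessatti: Sulla connessione delle superficie razionali reali. {\em Ann. Mat. Pura Appl.} {\bf23} (1914), 215--283.

\bibitem[CF]{cf} P.E. Conner, E.E. Floyd: Differentiable periodic maps. Springer-Verlag, Berlin (1964).

\bibitem[FG]{FG} J.F. Fernando, R. Ghiloni: Subfield-algebraic geometry. arXiv:2512.08975

\bibitem[F]{fu} W. Fulton: Intersection theory. Second edition. Springer-Verlag, Berlin (1998).

\bibitem[GS]{GS} R. Ghiloni, E. Savi: The Nash-Tognoli theorem over the rationals and its version for isolated singularities. arXiv:2302.04142

\bibitem[GG]{gg} M. Golubitsky, V. Guillemin: Stable mappings and their singularities. Springer-Verlag, New York (1973).

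\bibitem[Gr]{gr} M. Gromov: Singularities, expanders and topology of maps. Part 2. {\em Geom. Funct. Anal.} {\bf20} (2010), 416--526.

\bibitem[H]{hir} H. Hironaka: Resolution of singularities of an algebraic variety over a field of characteristic zero. {\em Ann. of Math.} (2) {\bf79} (1964), 109--326.

\bibitem[J]{jou} J.-P. Jouanolou: Th\'eor\`emes de Bertini et applications. Birkh\"auser, Boston (1983).

\bibitem[Kh]{kh} V. Kharlamov: Vari\'et\'es de Fano r\'eelles (d'apr\`es C. Viterbo). {\em Ast\'erisque} {\bf276} (2002), 189--206.

\bibitem[Ko1]{ko1} J. Koll\'ar: The Nash conjecture for threefolds. {\em Electron. Res. Announc. Amer. Math. Soc.} {\bf4} (1998), 63--73.

\bibitem[Ko2]{ko2} J. Koll\'ar: The Nash conjecture for nonprojective threefolds. arXiv:math/0009108

\bibitem[Man]{man} F. Mangolte: Topologie des vari\'et\'es alg\'ebriques r\'eelles de dimension 3. arXiv:1306.0234

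\bibitem[Mat]{mather} J.N. Mather: Stability of $C^\infty$ mappings. I. The division theorem. {\em Ann. of Math.} (2) {\bf87} (1968), 89--104.

\bibitem[Mk]{mk} G. Mikhalkin: Blowup equivalence of smooth closed manifolds. {\em Topology} {\bf36} (1997), 287--299.

\bibitem[Mi1]{mi1} J. Milnor: On the Stiefel-Whitney numbers of complex manifolds and of spin manifolds. {\em Topology} {\bf3} (1965), 223--230.

\bibitem[Mi2]{mi2} J. Milnor: Lectures on the $h$-cobordism theorem. Princeton University Press, Princeton (1965).

\bibitem[N]{nash} J. Nash: Real algebraic manifolds. {\em Ann. of Math.} (2) {\bf56} (1952), 405--421.

\bibitem[P]{por} I.R. Porteous: Simple singularities of maps. {\em Lecture Notes in Math.} {\bf192}, Springer-Verlag, Berlin (1971), 286--307.

\bibitem[Sa]{savi} E. Savi: A relative Nash-Tognoli theorem over $\Q$ and application to the $\Q$-algebraicity problem. arXiv:2302.04673

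\bibitem[Sei]{sei} H. Seifert: Algebraische Approximation von Mannigfaltigkeiten. {\em Math. Z.} {\bf41} (1936), 1--17.

\bibitem[Ser]{serre} J.-P. Serre: Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes. {\em C. R. Acad. Sci. Paris} {\bf258} (1964), 4194--4196.

\bibitem[Th]{thom} R. Thom: Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables. {\em Comment. Math. Helv.} {\bf28} (1954), 17--86.

\bibitem[To1]{to1} A. Tognoli: Su una congettura di Nash. {\em Ann. Scuola Norm. Sup. Pisa} (3) {\bf27} (1973), 167--185.

\bibitem[To2]{to2} A. Tognoli: Algebraic geometry and Nash functions. Academic Press, London-New York (1978).

\bibitem[Tg]{toug} J.-C. Tougeron: Id\'eaux de fonctions diff\'erentiables. Springer-Verlag, Berlin (1972).

\bibitem[W]{wall} C.T.C. Wall: Surgery on compact manifolds. Second edition. Amer. Math. Soc., Providence (1999).

\end{thebibliography}
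\end{document}
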